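\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\para}[1]{\medskip\refstepcounter{theorem}\noindent\textsc{\thetheorem\ #1.} ---\ }

\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}\def\Qb{\overline{\mathbb{Q}}}\def\QQl{\mathbb{Q}_\ell}
\def\HH{\mathrm{H}}\def\GB{\mathrm{G}_{\mathrm B}}\def\Ga{\mathrm{G}_{\mathrm{alg}}}
\def\Gl{\mathrm{G}_\ell}\def\Glc{\mathrm{G}_\ell^\circ}\def\der{\mathrm{der}}
\def\cA{\mathcal{A}}\def\cK{\mathcal{K}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}\def\cT{\mathcal{T}}
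\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\KS}{KS}\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ad}{ad}

\title{The Hodge and Tate conjectures for products of K3 surfaces\\ and abelian varieties of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper proves the theorem below. The conjectures that it mentions are recalled in \S\ref{conj}, earlier work is discussed in \S\ref{earlier}, and \S\ref{outline} describes the proof.

\begin{theorem}\label{main}
Let $K$ be a finitely generated subfield of $\CC$, and let $X$ be a finite product of K3 surfaces and abelian varieties over $K$. Assume that, over $\CC$, each simple factor $A$ of these abelian varieties satisfies one of the following conditions:
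\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $\dim A\le5$, and $A$ is not a fourfold with $\End^0(A)$ a non-Galois quartic CM field;
\item $A$ is of CM type;
\item $\dim A=n\le9$, and $\End^0(A)$ is an imaginary quadratic field that acts on $\Lie(A)$ with multiplicities $(n-1,1)$.
\end{enumerate}
Then the Hodge conjecture holds for $X_\CC$, and the Mumford--Tate and Tate conjectures hold for $X$.
\end{theorem}

We cannot remove the exception in (a): for such a fourfold, with $E=\End^0(A)$, we do not know whether the motive $\bigwedge_E^2\HH^1(A)$ comes from abelian varieties of CM type. The difficulty does not arise for powers.

\begin{corollary}\label{powers}
The Hodge, Mumford--Tate and Tate conjectures hold for every power of every abelian variety of dimension at most $5$ over a finitely generated subfield of $\CC$.
\end{corollary}

\para{The three conjectures}\label{conj}
Let $X/K$ be smooth and projective. The Hodge conjecture says that the Hodge classes in $\HH^{2i}(X(\CC),\QQ(i))$ are classes of algebraic cycles. The Tate conjecture says that, for every prime $\ell$, the Galois representation $\HH^*(X_{\bar K},\QQl)$ is semisimple, and that the invariants in $\HH^{2i}(X_{\bar K},\QQl(i))$ are spanned by classes of cycles. Let $\GB(X)$ be the Mumford--Tate group, and let $\Gl(X)$ be the Zariski closure of the Galois image. The Mumford--Tate conjecture says that $\Glc(X)=\GB(X)\otimes\QQl$ for every $\ell$. The Hodge and Mumford--Tate conjectures for $X$ together imply the Tate conjecture for $X$.

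\para{Earlier work}\label{earlier}
Moonen and Zarhin \cite{MZ95,MZ99} determined the Hodge classes on abelian varieties of dimension at most $5$, and Markman's theorem on Weil classes \cite{Ma} shows that they are algebraic. Preprints of OpenAI prove the Hodge conjecture for abelian varieties of CM type \cite{O1}, for products of K3 surfaces \cite{O2}, and for powers of an abelian variety of dimension at most $5$ with an action of an imaginary quadratic field \cite{O4}. They also prove that the Kuga--Satake correspondence of a K3 surface is algebraic \cite{O3}. The Hodge conjecture does not pass formally to products, which carry new classes. For instance, if $A$ is as in (c) and $Y$ is a suitable CM elliptic curve, then $A\times Y^{n-2}$ has Weil classes.

The Mumford--Tate conjecture does pass to products of abelian varieties and K3 surfaces, by work of Commelin \cite{Co16,Co19}. In dimension at most $5$ the case missing from the literature is that of fourfolds with geometric endomorphism ring $\ZZ$; see \cite{MZ95,No,Lo}. Such a fourfold might have Mumford--Tate group $\GSp_8$, and yet have the small Galois image of Mumford's examples. Its square would then violate the Tate conjecture. For the Tate conjecture on abelian fourfolds themselves, see Broe and Jiang \cite{BJ}.

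\para{Outline of the proof}\label{outline}
The proof has a geometric half and an arithmetic half, which are independent of each other.

The geometric half takes \cite{Ma,O1,O2,O3} as input. Section~\ref{motives} isolates a strengthening of the Hodge conjecture to which Goursat's lemma applies. Section~\ref{K3} verifies it for products of K3 surfaces. It also shows that several kinds of abelian varieties lie in the tensor category generated by K3 surfaces and CM abelian varieties. Here we use the half twists of van Geemen \cite{vG}; a link between Mumford's fourfolds and Kuga--Satake varieties was first found by Galluzzi \cite{Ga}. Section~\ref{Hodge} assembles these results.

The arithmetic half rules out the fourfolds described above. One of the three factors $\SL_2$ of the $\ell$-adic group moves such a fourfold through an infinite, Galois-stable set of isogenous varieties. Modulo most primes, all these varieties acquire an extra endomorphism, built from a second factor (Section~\ref{Frob}). The product formula then yields a modular form of small weight that vanishes at very many of them (Section~\ref{MT}). This is a determinant method in the spirit of Heath-Brown \cite{HB} and Walsh \cite{Wa}. A zero estimate shows that no such form exists (Section~\ref{zero}). Its proof follows the pattern of zero estimates on algebraic groups \cite{Ph}, with a monodromy argument of the kind used by Edixhoven and Yafaev \cite{EY}.

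\para{Notation and terminology}\label{notation}
\emph{Motive} means a homological motive over $\CC$ in the tensor category generated by abelian varieties and projective K3 surfaces. The standard conjectures hold for these varieties, so this category is semisimple and Tannakian \cite{An04}. We write $\langle M\rangle$ for the Tannakian subcategory generated by $M$ and $\QQ(1)$, and $\Ga(M)$ for its group with respect to Betti cohomology. It contains the Mumford--Tate group $\GB(M)$ of $M\oplus\QQ(1)$. The two groups are equal if and only if all Hodge classes in $\langle M\rangle$ are algebraic. We extend coefficients to $\Qb$ when convenient; characters and constituents are always taken over $\Qb$.

The Hodge cocharacter $\mu$ has weight $p$ on $\HH^{p,q}$. We fix a representative of its conjugacy class over $\Qb$, and a \emph{conjugate of $\mu$} is a Galois conjugate of it. A character of $\GB(M)$ is determined by its pairings with the conjugates of $\mu$. We write $\varpi$ for the character of $\QQ(-1)$. Two motives $M$ and $M'$ \emph{share a factor} if some simple ideal of $\Lie\GB(M\oplus M')^\der$ acts non-trivially on both.

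\section{Some remarks on homological motives}\label{motives}

The next theorem lists the results on algebraic cycles that we take as given.

\begin{theorem}\label{input}
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item \textup{\cite{O1}} The Hodge conjecture holds for complex abelian varieties of CM type.
\item \textup{\cite{O2}} It holds for finite products of complex projective K3 surfaces.
\item \textup{\cite{O3}} For every complex projective K3 surface, the Kuga--Satake embedding of its transcendental cohomology is induced by an algebraic cycle.
\item \textup{\cite{Ma}} Weil classes for an imaginary quadratic field are algebraic on all abelian fourfolds of Weil type, and on all abelian sixfolds of Weil type with discriminant $-1$.
\end{enumerate}
\end{theorem}

\begin{definition}
A motive \emph{has CM origin} if it lies in $\langle\HH^1(C)\rangle$ for an abelian variety $C$ of CM type. A motive $M$ is \emph{good} if $\Ga(M)=\GB(M)$ and every character of this group, viewed as a motive of rank $1$ with coefficients in $\Qb$, has CM origin.
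\end{definition}

\begin{lemma}\label{goursat}
Let $M_1,\dots,M_r$ be good motives, no two of which share a factor. Let $C$ be of CM type, and put $M=M_1\oplus\dots\oplus M_r\oplus\HH^1(C)$. Then $\Ga(M)=\GB(M)$.
\end{lemma}
\begin{proof}
We may enlarge $C$, so assume that $\langle\HH^1(C)\rangle$ contains all characters of all the $\GB(M_i)$. The kernel $N$ of $\Ga(M)\to\Ga(\HH^1(C))$ then lies in $\prod\GB(M_i)^\der$. By Goursat's lemma this product is $\GB(M)^\der$. By Theorem~\ref{input}(1), $\GB(M)$ surjects onto $\Ga(\HH^1(C))$. Hence $\Ga(M)=N\cdot\GB(M)=\GB(M)$.
\end{proof}

\begin{lemma}\label{twist}
Let $A$ and $A'$ be complex abelian varieties, and put $G=\GB(A\times A')$. Let $U$ and $U'$ be irreducible constituents of $\HH^1(A)$ and $\HH^1(A')$ that are isomorphic as modules over $\Lie G^\der$. If no conjugate of $\mu$ acts on $U$ by scalars, then $U\cong U'$. In particular $A$ and $A'$ have a common isogeny factor.
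\end{lemma}
\begin{proof}
We have $U'\cong U\otimes\xi$ for a character $\xi$. Each conjugate of $\mu$ has exactly the weights $0$ and $1$ on both $U$ and $U'$. So it pairs to zero with $\xi$.
\end{proof}

\section{Hodge theory of K3 surfaces and their Kuga--Satake varieties}\label{K3}

\para{Hodge structures of K3 type}\label{zarhin}
Let $T$ be an irreducible polarised Hodge structure of weight $0$ with Hodge numbers $(1,*,1)$. By Zarhin \cite{Za}, $E=\End(T)$ is a totally real field or a CM field. Write $T\otimes\Qb=\bigoplus T_\sigma$, where $\sigma$ runs through the embeddings of $E$, and put $n=\dim_ET$. The Mumford--Tate group acts on $T_\sigma$ through the full group $\SO_n$, with $n\ge3$, if $E$ is totally real. It acts through the full group $\GL_n$ if $E$ is CM. In the CM case each conjugate of $\mu$ is trivial on $T_\sigma$, or has weights $(\pm1,0,\dots,0)$.

If $\dim T\le19$, then $T$ is the transcendental part of $\HH^2(S)(1)$ for a projective K3 surface $S$. Indeed, its quadratic space embeds in the rational K3 lattice, because the codimension is at least $3$, and the period map is surjective. If $\dim T=[E:\QQ]=20$, the same holds for a suitable polarisation. For Taelman \cite{Tae} shows that every CM field of degree at most $20$ occurs, and conjugating the surface by $\mathrm{Aut}(\CC)$ gives every embedding of $E$. We use the letter $T$ for the motive too, and call it a \emph{K3 motive}.

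We let $\KS(T)$ be the abelian variety whose $\HH^1$ is the full Clifford algebra $\Cl(T)$. It is isogenous to the square of the usual Kuga--Satake variety. By Theorem~\ref{input}(3), left multiplication $T\otimes\Cl(T)\to\Cl(T)$ is a morphism of motives.

\begin{lemma}\label{vacuum}
Let $T$ be a K3 motive with $E$ a CM field. Then each $\det T_\sigma$ has CM origin, and $\Cl(T)\in\langle T\oplus\HH^1(C)\rangle$ for some $C$ of CM type. For every CM type $\Phi$ of $E$, the representation $\Cl(T)\otimes\Qb$ is a sum of copies of
\[
\nu_\Phi\otimes\bigotimes_{\sigma\notin\Phi}{\textstyle\bigwedge^*}T_\sigma,
\qquad\text{where $\nu_\Phi$ is the character with}\quad
\nu_\Phi^2=\varpi\prod_{\sigma\in\Phi}\det T_\sigma .
\]
\end{lemma}
\begin{proof}
The submotive $W_\Phi=\bigoplus_{\sigma\in\Phi}T_\sigma$ is maximal isotropic. Its annihilator $\Cl_\Phi=\{x: W_\Phi x=0\}$ is a non-zero submotive of $\Cl(T)\otimes\Qb$. By the usual description of the spin representation, the Mumford--Tate group acts on $\Cl_\Phi$ through $\nu_\Phi$, and multiplication is an isomorphism of motives
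\[
{\textstyle\bigwedge^*}W_{\bar\Phi}\otimes\Cl_\Phi\longrightarrow\Cl(T)\otimes\Qb .
\]
The derived group acts trivially on $\Cl_\Phi$. So $\Cl_\Phi$ lies in $\HH^1(C)\otimes\Qb$, where $C$ is the largest isogeny factor of $\KS(T)$ of CM type. Finally, let $\sigma\notin\Phi$, and let $\Phi'$ arise from $\Phi$ on replacing $\bar\sigma$ by $\sigma$. The isomorphism identifies $\det T_\sigma\otimes\Cl_\Phi$ with $\Cl_{\Phi'}$, so $\det T_\sigma$ has CM origin.
\end{proof}

\begin{proposition}\label{K3good}
Every finite sum $T=\bigoplus T_i$ of K3 motives is good.
\end{proposition}
\begin{proof}
Put $G=\GB(T)$. It equals $\Ga(T)$ by Theorem~\ref{input}(2). Up to a Tate twist, each character of $G$ occurs in a tensor product of the summands $T_{i,\sigma}$. Join two summands by an edge if some simple factor of $G^\der_{\Qb}$ acts non-trivially on both. Different components of this graph involve different simple factors. It is therefore enough to treat a character that occurs in a tensor product of summands from a single component.

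If all summands in the component are of type $\SO_n$, then $G$ acts through a semisimple group and the character is trivial. A summand of type $\GL_1$ is a component by itself, and has CM origin by Lemma~\ref{vacuum}.

Suppose that the component contains a summand $U$ of type $\GL_n$ with $n\ge3$. A neighbour $U'$ of $U$ is of type $\GL_n$, or else $n=4$ and $U'$ is of type $\SO_6$. The second case is impossible, since some conjugate of $\mu$ would have two weights of multiplicity $3$ on $U'$. So $U'$ is a twist of $U$ or $U^\vee$ by a character. As $n\ge3$, the weights listed in \S\ref{zarhin} force every conjugate of $\mu$ to pair to zero with that character. Thus the component consists of copies of $U$ and $U^\vee$. It gives only powers of $\det U$, which have CM origin by Lemma~\ref{vacuum}.

Suppose finally that the component contains a summand of type $\GL_2$. Then all its summands are of type $\GL_2$, $\SO_3$ or $\SO_4$, and the derived group acts through a product of copies of $\SL_2$. The element $(-1,\dots,-1)$ acts by $-1$ on the summands of type $\GL_2$, and trivially on the others. So our tensor product contains an even number of summands of type $\GL_2$.

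For two such summands $U=T_{i,\sigma}$ and $U'=T_{j,\sigma'}$ there is a character $\xi$ with $\xi^2=\det U\cdot\det U'$. It occurs in the tensor product of $U$, $U'$ and a shortest chain of summands of type $\SO_4$ that links their factors $\SL_2$. A character is determined by its restriction to the connected centre of $G$, so ours is a product of such $\xi$. It remains to prove that $\xi$ has CM origin.

Let $E_i=\End(T_i)$, with maximal totally real subfield $F_i$, and let $\epsilon_i$ be the embedding through which $E_i$ acts on $T_i^{1,-1}$. A conjugate of $\mu$ is either trivial on a given summand, or non-trivial in each of its factors $\SL_2$. So it is trivial on $U$ if and only if it is trivial on $U'$. In other words, for $\gamma\in\Gal(\Qb/\QQ)$,
\[
\gamma\sigma|_{F_i}=\epsilon_i|_{F_i}\iff\gamma\sigma'|_{F_j}=\epsilon_j|_{F_j}.
\]
It follows that $\sigma F_i=\sigma'F_j$. Hence $\xi$ is defined over the field $E'=\sigma E_i\cdot\sigma'E_j$, of degree at most $4[F_i:\QQ]=\dim T_i\le20$. Moreover $\langle\mu,\gamma\xi\rangle\in\{0,\pm1\}$, and the value $1$ is taken only if $\gamma\sigma=\epsilon_i$ and $\gamma\sigma'=\epsilon_j$. These two conditions determine $\gamma$ on $E'$.

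So the irreducible rational Hodge structure $T'$ that contains $\xi$ is either trivial, or a CM Hodge structure of K3 type and of dimension at most $20$. In the latter case it is realised by a K3 motive (\S\ref{zarhin}), which has CM origin by Lemma~\ref{vacuum}. By Theorem~\ref{input}(2), applied to $T\oplus T'$, the motive $\xi$ is a summand of $T'\otimes\Qb$.
\end{proof}

\begin{proposition}\label{dominate}
Let $A$ be a simple complex abelian variety, not of CM type, of one of the following kinds.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $A$ satisfies condition \textup{(c)} of Theorem~\ref{main}.
\item $A$ is a fourfold, and $\End^0(A)$ is a quartic CM field that is Galois over $\QQ$.
\item The Hodge group of $A$ is isogenous to $\Res_{F/\QQ}\SL_1(D)$, where $F$ is totally real of degree at most $3$, and $D$ is a quaternion algebra over $F$ that is split at exactly one real place. Moreover, $\HH^1(A)\otimes\Qb$ is a sum of copies of the tensor product of the $[F:\QQ]$ standard representations.
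\end{enumerate}
Then $\HH^1(A)\in\langle T\oplus\HH^1(C)\rangle$ for a K3 motive $T$ and some $C$ of CM type.
\end{proposition}
\begin{proof}
By Lemma~\ref{vacuum}, it suffices to find a K3 motive $T$ with $\End(T)$ a CM field, such that $\Cl(T)$ and $V=\HH^1(A)$ have a common constituent.

In cases (i) and (ii) put $E=\End^0(A)$. There is an embedding $\sigma$ such that $\mu$ has weights $(1,0,\dots,0)$ on $V_\sigma$. In case (ii) the remaining embeddings are $\tau$ and $\bar\tau$, with weights $(1,1)$ and $(0,0)$; see \cite{MZ95}. Let $\chi$ be the Hodge structure of weight $1$ and of rank $1$ over $E$ with CM type $\{\bar\sigma\}$, respectively $\{\bar\sigma,\tau\}$. Put $T=V\otimes_E\chi^{-1}$. This Hodge structure is irreducible of K3 type, and has dimension at most $18$. Now $V_\sigma=T_\sigma\otimes\chi_\sigma$. So we need a CM type $\Phi\ni\bar\sigma$ with $\nu_\Phi=\chi_\sigma$.

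In case (i) take $\Phi=\{\bar\sigma\}$. For $\gamma\in\Gal(\Qb/\QQ)$, both $\gamma\nu_\Phi$ and $\gamma\chi_\sigma$ pair with $\mu$ to $0$ if $\gamma\sigma=\sigma$, and to $1$ otherwise.

In case (ii) choose $\gamma_0$ with $\gamma_0\sigma=\tau$. Put $\rho=\gamma_0^{-1}\sigma\in\{\tau,\bar\tau\}$ and $\Phi=\{\bar\sigma,\rho\}$. After squaring, the required identity reads $\det V_\sigma=\varpi\det T_\rho$. Because $E$ is Galois, $\gamma\rho$ is determined by $\gamma\sigma$. If $\gamma\sigma$ is $\sigma,\bar\sigma,\tau,\bar\tau$, then $\gamma\rho$ is $\rho,\bar\rho,\sigma,\bar\sigma$ respectively. In these four cases the $\gamma$-conjugates of both sides pair with $\mu$ to $1,1,2,0$.

In case (iii) choose a CM quadratic extension $E$ of $F$ inside $D$. The Hodge structure of $A$ comes from a homomorphism $h$ from the unit circle to the factor $\SL_2(\RR)$, with weights $\pm1$ in the standard representation. The field $E$ gives a second such homomorphism $h'$, and we orient it so that it is conjugate to $h$ in $\SL_2(\RR)$. Let $T$ be the $\QQ$-vector space $D$, with the circle acting on $D\otimes\RR$ by $x\mapsto h(z)xh'(z)^{-1}$.

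This Hodge structure is irreducible of K3 type, of dimension at most $12$. It is polarised by the trace of the reduced norm, and $E$ acts on it by right multiplication. By Lemma~\ref{vacuum}, $\Cl(T)$ has the constituent $\nu_\Phi\otimes\bigotimes_{\sigma\notin\Phi}T_\sigma$. As a module over the derived Lie algebra, this is the tensor product of the standard representations. Each conjugate of $\mu$ is non-central in one of the factors, so Lemma~\ref{twist} applies.
\end{proof}

\section{The Hodge conjecture for products}\label{Hodge}

\para{Simple abelian varieties of dimension at most five}\label{list}
By \cite{MZ95} and \cite[\S2]{MZ99}, a simple complex abelian variety of dimension at most $5$ that is not of CM type belongs to one of the following classes.
\begin{enumerate}[nosep]
\item Elliptic curves, surfaces with quaternionic multiplication, fourfolds of Albert type III, and Mumford's fourfolds. These are as in Proposition~\ref{dominate}(iii). For type III, note that the Hodge group is a form of $\SO_4$ with real Lie algebra $\mathfrak{sl}_2\oplus\mathfrak{su}_2$. It is $\QQ$-simple, because a semisimple Hodge group has no compact factor over $\QQ$.
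\item $\End^0(A)$ is imaginary quadratic, with multiplicities $(2,1)$, $(3,1)$ or $(4,1)$.
\item Fourfolds for which $\End^0(A)$ is a quartic CM field. The Hodge group is the full unitary group.
\item The other varieties of Albert type I or II. The Hodge group is the centraliser of $\End^0(A)$ in the symplectic group.
\item $\End^0(A)$ is imaginary quadratic, with multiplicities $(2,2)$ or $(3,2)$. The Hodge group is the special unitary group, respectively the unitary group.
\end{enumerate}
In classes 4 and 5, the derived Lie algebra is $\QQ$-simple, has no compact real factor, and is not a form of $\mathfrak{sl}_2$. The constituents of $\HH^1(A)$ are the standard representations of its geometric factors, and their duals.

\begin{lemma}\label{45}
If $A$ is in class 4 or 5, then $\HH^1(A)$ is good.
\end{lemma}
\begin{proof}
Endomorphisms and polarisations are algebraic. So $\Ga(\HH^1(A))$ lies in the group of symplectic similitudes that commute with $\End^0(A)$. In class 4 this group is the Mumford--Tate group, and its characters are the powers of $\varpi$.

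In class 5 let $k=\End^0(A)$. The group of similitudes is $\GL_n\times\mathbb G_m$ over $\Qb$. Its characters are generated by $\varpi$ and the summands of $\det_k\HH^1(A)$. For multiplicities $(2,2)$, Theorem~\ref{input}(4) shows that $\det_k\HH^1(A)$ is a sum of Tate motives. This cuts the group down to the Mumford--Tate group.

For multiplicities $(3,2)$ the two groups are already equal. Take an elliptic curve $Y$ with CM by $k$ such that $A\times Y$ is of Weil type. Rescaling the polarisation of $Y$ makes the discriminant equal to $-1$. Then $\det_k\HH^1(A)\otimes_k\HH^1(Y)$ is a sum of Tate motives by Theorem~\ref{input}(4). Hence $\det_k\HH^1(A)$ has CM origin.
\end{proof}

\begin{proposition}\label{hodge}
If $X$ is as in Theorem~\ref{main}, then the Hodge conjecture holds for $X_\CC$.
\end{proposition}
\begin{proof}
By Proposition~\ref{dominate}, the motive of $X_\CC$ lies in the category generated by K3 motives $T_i$, an abelian variety of CM type, and pairwise non-isogenous varieties $A_j$ of class 4 or 5. By Lemma~\ref{twist} and the end of \S\ref{list}, no two of the $A_j$ share a factor.

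Suppose that $T_i$ and $A_j$ share a factor $\mathfrak h$. Since $\mathfrak h$ has no compact real factor, the maximal totally real subfield of $\End(T_i)$ is $\QQ$. Since $\mathfrak h$ is not a form of $\mathfrak{sl}_2$, it is the whole derived Lie algebra of $T_i$. So $\mathfrak h_\RR$ is $\mathfrak{so}(n-2,2)$ or $\mathfrak{su}(n-1,1)$. Comparison with classes 4 and 5 leaves only the orthogonal cases $n=4,5,6$.

In these cases the spin representations are the standard representations of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, $\mathfrak{sp}_4$ and $\mathfrak{sl}_4$, and their duals. By Lemma~\ref{twist}, $\KS(T_i)$ is isogenous to a power of $A_j$. Thus $T_i\in\langle\HH^1(A_j)\rangle$ by Theorem~\ref{input}(3), and we may discard $T_i$.

The sum of the remaining $T_i$ shares no factor with any $A_j$. We conclude by Proposition~\ref{K3good} and Lemmas \ref{45} and~\ref{goursat}.
\end{proof}

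\section{Several results on Frobenius endomorphisms of fourfolds}\label{Frob}

\para{Standing assumption}\label{standing}
In Sections \ref{Frob} to \ref{MT}, $A$ is a hypothetical abelian fourfold over a number field $K$, with $\End(A_{\bar K})=\ZZ$, for which the Mumford--Tate conjecture fails.

By \cite{MZ95}, the derived Lie algebra of each of $\GB(A)$ and $\Glc(A)$ is geometrically either $\mathfrak{sp}_8$, or $\mathfrak{sl}_2^3$ acting by the tensor product of the standard representations. We have $\Glc(A)\subset\GB(A)\otimes\QQl$ by \cite{De}, and the rank of $\Glc(A)$ is independent of $\ell$ by \cite{Se81}. So $\GB(A)=\GSp_8$, whereas $\Glc(A)$ is of the second kind for every $\ell$. After an isogeny and a finite extension of $K$, we may assume that $A$ is principally polarised and that all $\Gl(A)$ are connected.

For a place $v$ of good reduction, let $p$ and $q=q_v$ be the characteristic and the order of the residue field, and let $\pi$ be the Frobenius endomorphism. Let $\cP$ be the set of $v$ for which the eigenvalues of $\pi$ generate a free abelian group of rank $4$. By Serre \cite{Se81}, $\cP$ has density $1$. For $v\in\cP$ and $\ell\ne p$, the element $\pi$ generates a Zariski dense subgroup of a maximal torus of $\Gl(A)$. The eigenvalues are then identified with the eight weights of that torus.

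Among the ratios of two distinct eigenvalues, the roots are those that occur exactly four times. They form a set $I_v$ of three pairs $\{r,r^{-1}\}$, on which $\Gal(\Qb/\QQ)$ acts. The next lemma is close to Noot's analysis in \cite{No}. As in \cite{Co16}, the field of definition of the simple factors is recognised from its completions.

\begin{lemma}\label{field}
The splitting field $F$ of the Galois set $I_v$ is totally real, and does not depend on $v\in\cP$.
\end{lemma}
\begin{proof}
Complex conjugation maps an eigenvalue $\alpha$ to $q/\alpha$, so it inverts each root. For $\ell\ne p$, a decomposition group at $\ell$ acts on $I_v$ as it does on the geometric simple factors of $\Gl(A)^\der$. So, up to finitely many primes, the set of primes that split completely in $F$ does not depend on $v$. By Chebotarev's theorem this set determines $F$.
\end{proof}

\para{Fixed choices}\label{choices}
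Fix a prime $\ell>3$ that splits completely in the splitting field of the Frobenius polynomial of some $v_0\in\cP$ with $v_0\nmid\ell$. Then $\Gl(A)$ is split, and $\ell$ splits completely in $F$. Thus $V=V_\ell(A)$ is a tensor product $V_1\otimes V_2\otimes V_3$ of planes. The Galois representation $\rho$ on $V$ takes values in the image of $\prod\GL(V_i)$. Fix an embedding $\lambda\colon\Qb\to\Qb_\ell$, and put $\Lambda_0=T_\ell(A)$.

Polarise $A\otimes\cO_F$ by means of the trace form. Dividing by a maximal isotropic subgroup of the kernel of the polarisation, we get a principally polarised variety $B$, and an isogeny $A\otimes\cO_F\to B$ of degree prime to $\ell$. Enlarge $K$ so that $B$ and its $3$-torsion points are defined over $K$; this changes neither $F$ nor $\Gl(A)$. There is an orthogonal decomposition $T_\ell(B)=\Lambda_0\oplus\Lambda'$, in which $\Lambda_0$ is the part where $F$ acts through $\lambda$.

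Implied constants depend only on these choices. We remove finitely many places from $\cP$ as needed. The Rosati involution is denoted by $\dagger$.

\begin{lemma}\label{psi}
For every $v\in\cP$ there are an endomorphism $\psi\in F\otimes\QQ[\pi]$ of the reduction of $B$, and a positive integer $m\le q^{O(1)}$ prime to $p$, such that:
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item $\psi^\dagger\psi=m^2$;
\item on $V=\Lambda_0\otimes\QQl$, the endomorphism $\psi$ acts through $\End(V_2)$, with two distinct eigenvalues;
\item neither of these is an eigenvalue of $\psi$ on $\Lambda'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r$ be a root that belongs, under $\lambda$, to $\SL(V_2)$. Let $\Omega$ be the set of the four eigenvalues $\alpha$ for which $\alpha/r$ is also an eigenvalue. Let $\delta$ be the discriminant of the Frobenius polynomial, and put $\beta=\delta q(r-r^{-1})\ne0$. Let $Q$ be the polynomial of degree less than $8$ that takes the value $\beta$ on $\Omega$, and $-\beta$ at the other eigenvalues.

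By Lagrange's formula, the coefficients of $Q$ are algebraic integers. Replacing $r$ by $r^{-1}$ does not change $Q$, so $Q\in\cO_F[t]$. The element $u=Q(\pi)$ acts on $V$ as a non-zero traceless element of $\End(V_2)$. We have $u^\dagger=-u$, because $\alpha\mapsto q/\alpha$ exchanges $\Omega$ with its complement. Also $u^2=-d$, where $d=-\beta^2\in\cO_F$ is totally positive, with conjugates at most $q^{O(1)}$.

Fix $\theta\in\cO_F$ with $F=\QQ(\theta)$. On multiplying $u$ by $\theta+j$ for a suitable bounded integer $j$, we may assume that the conjugates of $d$ are distinct. The norm $m=N_{F/\QQ}(c^2+d)$ is a monic polynomial of degree at most $12$ in $c$. So for $p>13$ there is an integer $1\le c\le13$ with $p\nmid m$. Then
\[
\psi=m\,\frac{c+u}{c-u}=\frac{m}{c^2+d}\,(c+u)^2\ \in\ \cO_F\otimes\ZZ[\pi]
\]
satisfies (1), (2) and (3). To get an endomorphism of the reduction of $B$, multiply $\psi$ and $m$ by the degree of $A\otimes\cO_F\to B$.
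\end{proof}

\section{A zero estimate on Hecke orbits}\label{zero}

\para{The Hilbert--Siegel tower}\label{tower}
Let $G=\Res_{F/\QQ}\Sp(\HH_1(A,\QQ)\otimes F)$. Let $\mathcal D$ be its symmetric domain, of dimension $d$, and let $\tau\in\mathcal D$ be the point given by $B$. By \S\ref{standing}, the Hodge group of $\tau$ is the diagonal subgroup $\Sp_8\subset G$.

Let $\Gamma\subset G(\QQ)$ be the group of elements that stabilise $\Lambda'$ and all $T_{\ell'}(B)$ with $\ell'\ne\ell$, and that act trivially on $B[3]$. It is torsion free. By strong approximation it is dense in $\Sp(V)$. So for each compact open subgroup $\cK\subset\Sp(V)$ the quotient
\[
S(\cK)=\Gamma\backslash\bigl(\mathcal D\times\Sp(V)\bigr)/\cK
\]
is an irreducible smooth quasi-projective variety. We write $[z,g]$ for its points. Let $\cK_j\subset\Sp(\Lambda_0)$ be the principal congruence subgroup of level $\ell^{2j}$, and put $S=S(\cK_0)$.

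A \emph{form of weight $k$} is a section of $\omega^k$, where $\omega$ is the Hodge line bundle. The \emph{degree} of a subvariety is the degree, with respect to $\omega$, of its closure in the Baily--Borel compactification. It equals the volume for the invariant curvature form of $\omega$; see \cite{Mu}.

Let $\|\cdot\|$ be the operator norm attached to $\Lambda_0$, and put
\[
L_n=\{b\in\SL(V_1):\|b\|\le\ell^n\}\subset\Sp(V).
\]
Then $L_nL_{n'}\subset L_{n+n'}$, and the image of $\rho$ normalises $L_n$. The number of lattices $b\Lambda_0$ with $b\in L_n$ is $\gg\ell^n$, as one sees from the unipotent elements.

In the next two lemmas, $Y\ne\mathcal D$ is an irreducible component of the inverse image in $\mathcal D$ of a closed subvariety of $S$, and $\tau\in Y$. Each image $[Y,g]\subset S(\cK)$ is then a closed irreducible subvariety. Let $\Delta$ be the stabiliser of $Y$ in $\Gamma$.

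\begin{lemma}\label{bounded}
The group $\Delta$ is relatively compact in $\Sp(V)$.
\end{lemma}
\begin{proof}
The stabiliser of $\tau$ in $G(\QQ)$ is $\{\pm1\}$, so assume $\dim Y>0$. Put $\Delta_0=\Delta\cap\cK_0$. This is the monodromy group of the smooth locus of $[Y,1]$, and it is infinite. Let $M$ be the identity component of its Zariski closure. The group $\Delta$ commensurates $\Delta_0$, so it normalises $M$.

By the theorem of Deligne and Andr\'e \cite{An92}, $M$ is normal in the generic Mumford--Tate group on $Y$. Hence it is normalised by the diagonal $\Sp_8$. The adjoint representation of $\Sp_8$ is absolutely irreducible, so $\Lie M=\mathfrak{sp}_8\otimes F'$ for a non-zero $\QQ$-subspace $F'\subset F$. Since $\Lie M$ is a Lie algebra, $F'$ is a subfield.

Suppose that $F'\ne F$. Take an embedding $\lambda'\ne\lambda$ of $F$ in $\QQl$ that agrees with $\lambda$ on $F'$. An element $\gamma\in G(\QQ)$ that normalises $M$ satisfies $\lambda(\gamma)=\pm\lambda'(\gamma)$. For $\gamma\in\Gamma$ the right-hand side is integral, which proves the lemma in this case.

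Suppose that $F'=F$. Then $\Delta$ is Zariski dense in $G$, so the Lie algebra of its closure in $G(\RR)$ is an ideal. If this ideal were non-zero, then $Y$ would be stable under a simple factor of $G(\RR)$. Its image in $S$ would be dense, because $\Gamma\cap\cK_0$ is an irreducible lattice. This contradicts $Y\ne\mathcal D$. So $\Delta$ is discrete. As $\Delta_0\backslash Y$ has finite volume, $[\Delta:\Delta_0]$ is finite.
\end{proof}

\begin{lemma}\label{count}
Let $Z\subset S$ be a subvariety. The number of cosets $g\cK_0$ with $[Y,g]=Z$ is $\ll\deg Z$, uniformly in $Y$ and $Z$.
\end{lemma}
\begin{proof}
These cosets, if there are any, form one orbit under $\Delta$. Let $\Delta_g$ be the stabiliser of one of them. The map $\Delta_g\backslash Y\to Z$ is birational, so
\[
\deg Z=[\Delta:\Delta_g]\cdot\vol(\Delta\backslash Y).
\]
By Lemma~\ref{bounded}, $\Delta$ lies in a maximal compact subgroup $\cK$ of $\Sp(V)$. Then $\vol(\Delta\backslash Y)$ is the degree of a subvariety of $S(\cK)$. There are finitely many conjugacy classes of such $\cK$, so this degree is $\gg1$.
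\end{proof}

\begin{proposition}\label{zeroest}
There is a constant $c_0$ with the following property. If a non-zero form $f$ of weight $k\ge2$ on $S$ vanishes at $[\tau,b]$ for all $b\in L_n$, then $n\le c_0\log k$.
\end{proposition}
\begin{proof}
For $b\in L_j$, the translate $[z,g]\mapsto f([z,gb])$ is a non-zero form of weight $k$ on $S(\cK_j)$. Let $Z_j\subset S(\cK_j)$ be the common zero locus of these translates. By B\'ezout's inequality, the sum of the degrees of its irreducible components is $\ll k^d\ell^{72j}$.

Let $c_1$ be a large constant. Define $j_0=0$ and $j_{i+1}=j_i+\lceil c_1(j_i+\log k)\rceil$. Then $j_d\ll\log k$, so it suffices to derive a contradiction for $n=j_d$.

For $b\in L_{n-j_i}$ the point $[\tau,b]$ lies on $Z_{j_i}$. Let $e_i$ be the largest dimension of $Z_{j_i}$ at one of these points. Then $d>e_0\ge e_1\ge\dots\ge e_d\ge0$, so $e_i=e_{i+1}$ for some $i$. Choose $b_0\in L_{n-j_{i+1}}$ and $Y\ni\tau$ such that $[Y,b_0]$ is a component of $Z_{j_{i+1}}$ of dimension $e_i$.

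For every $b\in L_{j_{i+1}-j_i}$, the variety $[Y,b_0b]$ lies in $Z_{j_i}$ and passes through $[\tau,b_0b]$. It has dimension $e_i$, so it is a component of $Z_{j_i}$. Projection to $S$ does not increase degrees. By Lemma~\ref{count}, the number of cosets $b_0b\cK_0$ is therefore $\ll k^d\ell^{72j_i}$. But this number is $\gg\ell^{j_{i+1}-j_i}$, which is a contradiction if $c_1$ is large enough.
\end{proof}

\section{The Mumford--Tate conjecture for abelian fourfolds}\label{MT}

\para{Moduli points}\label{moduli}
Let $\cA$ be the moduli scheme, over $\ZZ[\zeta_3,1/3]$, of principally polarised abelian varieties of dimension $\dim B$ with symplectic level $3$ structure. Embed its minimal compactification $\bar\cA$ in a projective space $\PP$, with $\cO(1)$ a power of $\omega$ \cite[V.2]{FC}. In each fibre the boundary has codimension at least $2$.

A self-dual lattice $\Lambda\subset V$ determines a point $B_\Lambda\in\cA(\bar K)$. It is the variety that is $\ell$-power quasi-isogenous to $B$ and has Tate module $\Lambda\oplus\Lambda'$. An element $\sigma$ of the Galois group maps $B_\Lambda$ to $B_{\rho(\sigma)\Lambda}$. If $\ell^j\Lambda_0\subset\Lambda\subset\ell^{-j}\Lambda_0$, then the Weil height of $B_\Lambda$ in $\PP$ is $\ll1+j$. This follows from Faltings' isogeny lemma and his comparison of heights \cite{Fa}. In the same way each $z\in\mathcal D$ gives points $B_{z,\Lambda}\in\cA(\CC)$, with $B_{\tau,\Lambda}=B_\Lambda$.

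We shall record a deep level structure by a short list of isogenous varieties. Let $e\ge1$, and put $N=\ell^{2e}$.

\begin{lemma}\label{lattices}
There are a constant $a$, independent of $e$, and self-dual lattices $\Lambda_1,\dots,\Lambda_s$ between $\ell^e\Lambda_0$ and $\ell^{-e}\Lambda_0$, with $s\ll e$, that have the following property. If $\cK^{(t)}\subset\Sp(V)$ is the stabiliser of $\Lambda_0,\dots,\Lambda_t$, then
\[
[\cK^{(t-1)}:\cK^{(t)}]\le a\quad(1\le t\le s),\qquad[\cK_0:\cK^{(s)}]\gg N^{36}.
\]
\end{lemma}
\begin{proof}
Choose a basis of $\Lambda_0$. For each basis vector, and for each sum of two distinct basis vectors, choose two Lagrangian summands that contain it and meet in a line modulo $\ell$. List the lattices $\ell^{-j}P+\ell^j\Lambda_0$, for these finitely many summands $P$ and $1\le j\le e$, in order of increasing $j$.

An element of $\cK_0$ stabilises such a lattice if and only if it stabilises $P$ modulo $\ell^{2j}$. So the successive indices are bounded. An element of $\cK^{(s)}$ is scalar modulo $N$, and $\dim\Sp_8=36$.
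\end{proof}

For $z\in\mathcal D$, and $h\in\GSp(V)$ with unit multiplier, put
\[
y(z,h)=(B_{z,h\Lambda_0},\dots,B_{z,h\Lambda_s})\in\PP^{s+1},
\qquad
\Sigma_n=\{y(\tau,h):h\in L_n\cdot\rho(\Gal(\bar K/K))\}.
\]
The set $\Sigma_n$ is finite and Galois stable. Let $\mathcal R$ be the space of multihomogeneous polynomials of degree $a$ in each of the $s+1$ sets of variables. For a subset $\Sigma$ of $\PP^{s+1}$ over any field, let $\rk\Sigma$ be the codimension in $\mathcal R$ of the space of polynomials that vanish on $\Sigma$.

\begin{lemma}\label{lower}
For very general $z\in\mathcal D$ we have $\rk\{y(z,\kappa):\kappa\in\cK_0\}\gg N^{36}$.
\end{lemma}
\begin{proof}
The endomorphism algebra at $z$ is $F$, and its only elements that preserve the polarisation are $\pm1$. So distinct lattices $\Lambda$ give distinct points $B_{z,\Lambda}$. Hence the set has $[\cK_0:\cK^{(s)}]$ elements.

Once the first $t$ coordinates of one of its points are given, there are at most $a$ possibilities for the next one. A form of degree $a$ can vanish at all but a prescribed one of these. A product of $s+1$ such forms is an element of $\mathcal R$ that vanishes at all but a prescribed point of the set.
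\end{proof}

The next lemma is the crux. Its exponent is smaller than $36$, and its bound does not involve $n$.

\begin{lemma}\label{upper}
Let $w$ be a place of $\bar K$ above $v\in\cP$. The reduction of $\Sigma_n$ modulo $w$ has rank $\ll(qe)^{O(1)}N^{35}$.
\end{lemma}
\begin{proof}
We work over $\bar{\mathbb F}_p$, and take $\psi$ and $m$ from Lemma~\ref{psi}. We compactify a finite \'etale cover of $\cA$ by normalising $\bar\cA$ in it. Sections of the pull-back of $\cO(k)$ extend to this compactification, because the boundary has codimension at least $2$. Isogenies of degree prime to $p$ identify Hodge bundles. Degrees are taken with respect to $\cO(1)$.

\emph{The endomorphism.} Let $\cA_m\to\cA$ be the finite \'etale cover that classifies a Lagrangian subgroup of the $m^2$-torsion, together with a level structure on the quotient. Its degree is $q^{O(1)}$. Passing to the quotient gives a second map $\cA_m\to\cA$. Let $W$ be the locus where the two maps agree. It is cut out by sections of $\cO(2)$. By B\'ezout's inequality, the degrees of the closures of its components have sum at most $q^{O(1)}$. On $W$ the quotient map is an endomorphism of the universal family, which we also call $\psi$.

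Let $h=b\rho(\sigma)$ with $b\in L_n$. On $V$ the endomorphism $\psi$ commutes with $b$, so it preserves the lattice $h\Lambda_0=b\Lambda_0$. Thus $\psi$ is an endomorphism of the reduction of $B_{h\Lambda_0}$, and this pair defines a point of $W$.

\emph{The level structure.} Let $W'$ be an irreducible component of $W$ that contains such a point. The two eigenvalues in Lemma~\ref{psi}(2) cut out a local subsystem $\cT$ of rank $8$ in the $\ell$-adic Tate module over $W'$. It is an orthogonal direct summand, since this is true at our point.

Consider the symplectic similitudes $\eta\colon\Lambda_0\xrightarrow{\sim}\cT$ with $\eta^{-1}\psi\eta\in\End(V_2)$. Their classes modulo $N$ form a finite \'etale cover $W''\to W'$. The lattices $\eta(\Lambda_t)\oplus\cT^\perp$ depend only on the class of $\eta$, and define a morphism $W''\to\cA^{s+1}$. Since $\rho(\sigma)$ normalises $\End(V_2)$, we may take $\eta=h$ at our point. So the images of the $W''$ cover the reduction of $\Sigma_n$.

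We now bound the degree of $W''\to W'$. The element $\eta^{-1}\psi\eta$ lies in $\End(V_2)\cap\End(\Lambda_0)$ and has a prescribed trace. So there are at most $N^3$ possibilities for it modulo $N$. Two classes $\eta$ with the same value differ by an endomorphism of $\cT/N\cT$ that commutes with $\psi$.

The kernel of $\ad\psi$ on $\End(\cT)$ has rank $32$. Moreover $\ad\psi\cdot((\ad\psi)^2-\delta')=0$, where $\delta'$ is the square of the difference of the two eigenvalues. If $x$ commutes with $\psi$ modulo $N$, then $\delta'x\equiv(\delta'-(\ad\psi)^2)x$, and the right-hand side lies in that kernel. Now $\delta'$ is a non-zero element of $\cO_F$, with conjugates of absolute value at most $4m^2$. So there are at most $q^{O(1)}N^{32}$ such $x$ modulo $N$. Altogether $W''\to W'$ has degree at most $q^{O(1)}N^{35}$.

\emph{The rank.} Let $\cA^+\to\cA_m$ be the finite \'etale cover that classifies, in addition, $s$ self-dual lattices between $\ell^e$ and $\ell^{-e}$ times the Tate module. The maps $W''\to\cA^{s+1}$ factor through $\cA^+$. The closures of their images in its compactification have total degree at most $q^{O(1)}N^{35}$. Elements of $\mathcal R$ give sections of $\mathcal L=\cO(a(s+1))$ on this compactification.

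The bundle $\mathcal L$ is ample and globally generated. So an integral projective subvariety $Z$ satisfies $h^0(Z,\mathcal L)\le\deg_{\mathcal L}Z+\dim Z$, by the lower bound for the degree of a non-degenerate projective variety. Summing over the components gives the lemma.
\end{proof}

\begin{lemma}\label{product}
Let $x$ be sufficiently large. Suppose that the reduction of $\Sigma_n$ has rank at most $\frac12\rk\Sigma_n$ at every place above every $v\in\cP$ with $q_v\le x$. Then $x\ll e(n+e)$.
\end{lemma}
\begin{proof}
Put $r=\rk\Sigma_n$. Choose $r$ points of $\Sigma_n$ and $r$ monomials in $\mathcal R$ whose evaluation determinant $\Theta$ is non-zero. We take the coordinates in a finite extension $K'$ of $K$ inside $K(B[\ell^\infty])$, so $K'/K$ is unramified at the places in $\cP$.

At a place $w$ of $K'$, divide $|\Theta|_w$ by the $a$-th powers of the maximum norms of the $r(s+1)$ coordinate vectors. The result is at most $r!$ if $w$ is archimedean, and at most $1$ otherwise. Suppose that $w$ lies above some $v\in\cP$ with $q_v\le x$. The matrix formed with $w$-primitive coordinates has rank at most $r/2$ modulo $w$, so its determinant has valuation at least $r/2$.

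By \S\ref{moduli}, each coordinate of a point of $\Sigma_n$ has height $\ll n+e$. The product formula therefore gives
\[
\frac{r}{2[K:\QQ]}\sum_{v\in\cP,\ q_v\le x}\log q_v\ \le\ \log r!+O\bigl(r(s+1)(n+e)\bigr).
\]
The sum is $\gg x$, because $\cP$ has density $1$. Also $\log r\le\log\dim\mathcal R\ll e$. Dividing by $r$ proves the lemma.
\end{proof}

\begin{theorem}\label{fourfold}
The Mumford--Tate conjecture holds for every abelian fourfold over a number field with geometric endomorphism ring $\ZZ$.
\end{theorem}
\begin{proof}
Suppose that $A$ is a counterexample, as in \S\ref{standing}. Let $x$ be large, and put $n=\lfloor\sqrt x\rfloor$ and $e=\lceil c_2\log x\rceil$ for a large constant $c_2$. The conclusion of Lemma~\ref{product} fails. So Lemma~\ref{upper} gives
\[
\rk\Sigma_n\ll(xe)^{O(1)}N^{35}.
\]
If $c_2$ is large enough, this is smaller than the rank in Lemma~\ref{lower}. Hence some $P\in\mathcal R$ vanishes on $\Sigma_n$, but not at all points $y(z,\kappa)$.

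The rule $[z,g]\mapsto P(y(z,g))$ defines a non-zero form of weight $\ll e$ on the irreducible variety $S(\cK_e)$. Its norm to $S$ is a non-zero form of weight $\ll eN^{36}\le x^{O(1)}$. This form vanishes at $[\tau,b]$ for all $b\in L_n$. Proposition~\ref{zeroest} now gives $\sqrt x\ll\log x$, which is false for large $x$.
\end{proof}

\section{The main theorem: the three conjectures for products}\label{final}

\begin{lemma}\label{MTall}
Let $A$ be an absolutely simple abelian variety over a finitely generated field $K\subset\CC$. Assume that $\dim A\le5$, or that $A$ satisfies \textup{(b)} or \textup{(c)} of Theorem~\ref{main}. Then the Mumford--Tate conjecture holds for $A$.
\end{lemma}
\begin{proof}
First let $K$ be a number field. The conjecture is classical for elliptic curves and for varieties of CM type. In prime dimension it is due to Serre, Tankeev and Chi; see \cite{Ta87,Ch,Lo}. For fourfolds it is \cite{MZ95} together with Theorem~\ref{fourfold}.

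In case (c), Faltings' theorem \cite{Fa} shows that $\Glc(A)$ is reductive and acts irreducibly on both $n$-dimensional eigenspaces of $\End^0(A)$. A Hodge--Tate cocharacter has two weights on each, with the coprime multiplicities $n-1$ and $1$. So the derived group is geometrically $\SL_n$, by \cite[\S4]{Se67}. The connected centres of $\Glc(A)$ and $\GB(A)\otimes\QQl$ always agree \cite[Theorem~1.3.1]{Va}. Hence the two groups are equal.

For general $K$, fix $\ell$ and spread $A$ out over a smooth variety over a number field. By Serre \cite{Se81}, some closed fibre $A_s$ has the same $\ell$-adic monodromy group as $A$. By Faltings' theorem it has the same geometric endomorphism algebra, so the conjecture holds for $A_s$. The Hodge classes on powers of $A_s$ are fixed by $\Glc(A)$, and hence by a subgroup of finite index in the geometric monodromy group. By the theorem of the fixed part they are Hodge classes on every fibre. Thus $\GB(A)\otimes\QQl\subset\GB(A_s)\otimes\QQl=\Glc(A)$. The reverse inclusion is \cite{De}.
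\end{proof}

\para{Proof of Theorem~\ref{main}}
The Hodge conjecture for $X_\CC$ is Proposition~\ref{hodge}. The Mumford--Tate conjecture is insensitive to isogenies and to finite extensions of $K$. It holds for the simple abelian factors by Lemma~\ref{MTall}. A K3 surface has an abelian motive in the sense of Andr\'e, and satisfies the conjecture by theorems of Tankeev and Andr\'e; see \cite{An96,An04}. Commelin \cite{Co19} proves that the conjecture holds for the direct sum of two abelian motives over $K$ if it holds for each of them. So it holds for $X$. The Tate conjecture follows, as recalled in \S\ref{conj}. \hfill$\square$

\para{Proof of Corollary~\ref{powers}}
The Mumford--Tate conjecture follows from Lemma~\ref{MTall} and \cite{Co19}, so only the Hodge conjecture is at issue. By Theorem~\ref{main}, we may assume that the variety is isogenous over $\CC$ to $A$ or to $A\times Y$. Here $Y$ is an elliptic curve, and $A$ is a fourfold whose endomorphism algebra is a non-Galois quartic CM field.

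The Hodge group of $A$ is the full unitary group (\S\ref{list}). Its centre is a $\QQ$-simple torus of dimension $2$, and its derived group is $\QQ$-simple of dimension $6$. The Hodge group of $Y$ has dimension $1$ or $3$. By Goursat's lemma, the Hodge group of $A\times Y$ is the product of the two. In both cases it is therefore the full centraliser of the endomorphisms in the symplectic group. As in Lemma~\ref{45}, it follows that $\Ga=\GB$. \hfill$\square$

\begin{thebibliography}{MZ99}\small
\bibitem[An92]{An92} Y.~Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).
\bibitem[An96]{An96} Y.~Andr\'e, On the Shafarevich and Tate conjectures for hyperk\"ahler varieties, \emph{Math. Ann.} 305 (1996).
\bibitem[An04]{An04} Y.~Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses 17, SMF, 2004.
\bibitem[BJ]{BJ} M.~Broe and R.~Jiang, The Tate conjecture for abelian fourfolds, arXiv:2611.30237.
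\bibitem[Ch]{Ch} W.~Chi, On the $\ell$-adic representations attached to simple abelian varieties of type IV, \emph{Bull. Austral. Math. Soc.} 44 (1991).
\bibitem[Co16]{Co16} J.~Commelin, The Mumford--Tate conjecture for the product of an abelian surface and a K3 surface, \emph{Doc. Math.} 21 (2016).
\bibitem[Co19]{Co19} J.~Commelin, The Mumford--Tate conjecture for products of abelian varieties, \emph{Algebr. Geom.} 6 (2019).
\bibitem[De]{De} P.~Deligne, Hodge cycles on abelian varieties, in Lecture Notes in Math. 900, Springer, 1982.
\bibitem[EY]{EY} B.~Edixhoven and A.~Yafaev, Subvarieties of Shimura varieties, \emph{Ann. of Math.} 157 (2003).
\bibitem[Fa]{Fa} G.~Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, \emph{Invent. Math.} 73 (1983).
\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Ga]{Ga} F.~Galluzzi, Abelian fourfold of Mumford-type and Kuga--Satake varieties, \emph{Indag. Math.} 11 (2000).
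\bibitem[vG]{vG} B.~van Geemen, Half twists of Hodge structures of CM-type, \emph{J. Math. Soc. Japan} 53 (2001).
\bibitem[HB]{HB} D.~R.~Heath-Brown, The density of rational points on curves and surfaces, \emph{Ann. of Math.} 155 (2002).
\bibitem[Lo]{Lo} D.~Lombardo, On the $\ell$-adic Galois representations attached to nonsimple abelian varieties, \emph{Ann. Inst. Fourier} 66 (2016).
\bibitem[Ma]{Ma} E.~Markman, Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds, arXiv:2502.03415.
\bibitem[MZ95]{MZ95} B.~Moonen and Yu.~Zarhin, Hodge classes and Tate classes on simple abelian fourfolds, \emph{Duke Math. J.} 77 (1995).
\bibitem[MZ99]{MZ99} B.~Moonen and Yu.~Zarhin, Hodge classes on abelian varieties of low dimension, \emph{Math. Ann.} 315 (1999).
\bibitem[Mu]{Mu} D.~Mumford, Hirzebruch's proportionality theorem in the non-compact case, \emph{Invent. Math.} 42 (1977).
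\bibitem[No]{No} R.~Noot, Abelian varieties with $\ell$-adic Galois representation of Mumford's type, \emph{J. Reine Angew. Math.} 519 (2000).
\bibitem[O1]{O1} OpenAI, The rational Hodge conjecture for CM abelian varieties, preprint, 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, The rational Hodge conjecture for products of K3 surfaces, preprint, 2026, ibid.
\bibitem[O3]{O3} OpenAI, Algebraicity of Kuga--Satake correspondences for K3 surfaces, preprint, 2026, ibid.
\bibitem[O4]{O4} OpenAI, Weil classes and Hodge classes on abelian powers, preprint, 2026, ibid.
\bibitem[Ph]{Ph} P.~Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, \emph{Bull. Soc. Math. France} 114 (1986).
\bibitem[Se67]{Se67} J-P.~Serre, Sur les groupes de Galois attach\'es aux groupes $p$-divisibles, in \emph{Proc. Conf. Local Fields}, Springer, 1967.
\bibitem[Se81]{Se81} J-P.~Serre, Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981, in \emph{\OE uvres IV}, Springer, 2000.
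\bibitem[Tae]{Tae} L.~Taelman, K3 surfaces over finite fields with given $L$-function, \emph{Algebra Number Theory} 10 (2016).
\bibitem[Ta87]{Ta87} S.~G.~Tankeev, Cycles on simple abelian varieties of prime dimension over number fields, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 51 (1987).
\bibitem[Va]{Va} A.~Vasiu, Some cases of the Mumford--Tate conjecture and Shimura varieties, \emph{Indiana Univ. Math. J.} 57 (2008).
\bibitem[Wa]{Wa} M.~Walsh, The algebraicity of ill-distributed sets, \emph{Geom. Funct. Anal.} 24 (2014).
\bibitem[Za]{Za} Yu.~Zarhin, Hodge groups of K3 surfaces, \emph{J. Reine Angew. Math.} 341 (1983).
\end{thebibliography}

\end{document}
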